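\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Smooth solvability of singular Vlasov equations\\ for open sets of unstable data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Vlasov-Dirac-Benney and kinetic incompressible Euler equations on $\T^d$, $d\ge2$, have local $C^\infty$ solutions for all data in certain open sets of smooth, everywhere Penrose unstable functions. No analyticity is assumed. Such open sets exist arbitrarily close to the two-stream equilibria, near which the Cauchy problem is ill-posed. Each of these data has a continuum of smooth solutions. The proof is a Nash iteration in which the quasilinear diffusion produced by short neutral wave pulses controls all the growing modes.
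\end{abstract}

\section{Introduction}

In this paper, we show that two kinetic equations which are ill-posed in the sense of Hadamard can nevertheless be solved, in the class of smooth functions, for every datum in an open set of unstable smooth data.

\bigskip

Hadamard's notion of well-posedness has three parts: existence, uniqueness, and continuous dependence. For linear equations they are tied together by the closed graph theorem, and Lax \cite{Lax} and Mizohata \cite{Mi} showed that unique solvability for $C^\infty$ data forces hyperbolicity. For nonlinear equations the three parts must be examined separately. For non-hyperbolic first-order systems, M\'etivier \cite{M05} proved that the solution map is not H\"older continuous, and that most $H^{s'}$ data have no $H^s$ solution when $s'$ is less than about $2s$; see also \cite{NT}. For elliptic systems and complex scalar equations, the data must moreover satisfy analyticity conditions, so that most $C^\infty$ data have no solution \cite{M05,LMX}.

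Han-Kwan and Nguyen \cite{HKN} proved the failure of H\"older continuity for the hydrostatic Euler equations and for two singular Vlasov equations. Their solutions are analytic, and their theorem leaves open whether unstable data that are merely smooth have any solution. The results just recalled suggest that they typically do not. \emph{We prove that, for the two Vlasov equations in dimension $d\ge 2$, there are open sets of unstable data on which existence always holds and uniqueness always fails.}

\subsection{Kinetic incompressible Euler and Vlasov-Dirac-Benney equations}

Let $\T^d=\R^d/(2\pi\mathbb Z)^d$ and $\kappa\in\{0,1\}$. We consider
\begin{equation}\label{V}
\partial_tf+v\cdot\nabla_xf-\nabla_x\vp\cdot\nabla_vf=0,\qquad f|_{t=0}=f_0,
\end{equation}
\begin{equation}\label{C}
\rho:=\int_{\R^d}f\,dv=1+\kappa\vp .
\end{equation}
The case $\kappa=0$ is Brenier's kinetic incompressible Euler system \cite{Br}, and $\kappa=1$ is the Vlasov-Dirac-Benney system. They are the quasineutral limits of the Vlasov-Poisson equations for electrons and for ions. Given $v_*>0$, we take data in the set $\cX$ of nonnegative functions in $C^\infty(\T^d\times\R^d)$ supported in $|v|\le v_*$. When $\kappa=0$ we also impose the necessary conditions $\int f_0\,dv=1$ and $\dv\int vf_0\,dv=0$. The set $\cX$ carries the $C^\infty$ topology.

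The modes $e^{i(\tau t+\xi\cdot x)}$ of the linearization at a profile $g\in C_c^\infty(\R^d)$ are given by the zeros of
\begin{equation}\label{D}
D[g](\tau,\xi)=i\int_0^\infty\!\!\int e^{-ir(\tau+\xi\cdot v)}\xi\cdot\nabla g\,dv\,dr-\kappa
=|\xi|^2\int\frac{g\,dv}{(\tau+\xi\cdot v-i0)^2}-\kappa .
\end{equation}
This function is smooth on $\{\Im\tau\le0,\ \xi\in\R^d\setminus0\}$ and homogeneous of degree zero. The profile is \emph{Penrose unstable} if $D[g]$ has a zero with $\Im\tau<0$; by homogeneity, the growth rates are then unbounded. A zero $\zeta=(\tau,\xi)$ with $\tau$ real is a \emph{neutral mode}, and $\xi$ is a \emph{neutral wave vector}.

\bigskip

Local existence is known in two situations. The first is that of analytic data \cite{Gr,JN,BFJJ}; see also \cite{LB}. The second is that of stable Sobolev data, treated by Bardos-Besse \cite{BB} and Han-Kwan-Rousset \cite{HKR} for $\kappa=1$, and by Bian-Grenier \cite{BG} for $\kappa=0$, $d=1$. Near unstable equilibria, ill-posedness was proved by Bardos-Nouri \cite{BN}, Han-Kwan-Nguyen \cite{HKN} and Baradat \cite{Ba}. To our knowledge, no existence theorem is available for an open set of unstable smooth data.

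As for uniqueness, M\'etivier \cite{M93} constructed analytic nonlinear systems having two smooth solutions with the same data. The recent examples for the Vlasov-Poisson system concern weak solutions \cite{HWX} or forced equations \cite{Ia}.

\bigskip

Our main result is the following.

\begin{theorem}[Solvability for open sets of unstable data]\label{t-main}
Let $d\ge2$ and $\kappa\in\{0,1\}$. Let $\mu\in C_c^\infty(\R^d)$ be a probability density whose neutral wave vectors span $\R^d$, and let $v_*$ be large enough. Every neighborhood of $\mu$ in $\cX$ contains a nonempty open subset $\mathcal U$ of $\cX$ such that, for every $f_0\in\mathcal U$:
\begin{enumerate}
\item the profile $f_0(x,\cdot)$ is Penrose unstable for every $x\in\T^d$;
\item for some $T>0$, the problem \eqref{V}-\eqref{C} has a solution $(f,\vp)$ which is $C^\infty$ on $[0,T]\times\T^d\times\R^d$, with $f\ge0$ compactly supported;
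\item there is a continuum of such solutions, and no two of the functions $f$ coincide on an interval $[0,T']$, $T'>0$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The assumption on $\mu$ holds for the two-stream instability. If $\mu$ is even, then $\xi\mapsto D[\mu](0,\xi)$ is real and even. If it takes both signs, its zeros cannot lie in a hyperplane. Now let $\mu=\frac12(g(v-u)+g(v+u))$, with $g$ radial and nonincreasing. Then $D[\mu](0,\xi)<0$ for $\xi\perp u$, and Penrose's criterion for the two-stream instability is that $D[\mu](0,\xi)>0$ for some $\xi$.

The assumption also holds whenever $\mu$ is unstable in one direction and $D[\mu](\cdot,\xi)$ has no zero in another. Indeed, suppose that the neutral wave vectors lie in a hyperplane. By the argument principle, the number of unstable zeros is constant, hence positive, off this hyperplane. By compactness, every direction then carries a zero.
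\end{remark}

The theorem makes no claim about unstable data outside the sets $\mathcal U$. The proof does not apply in dimension one, nor to the hydrostatic Euler equations.

\subsection{The mechanism}

In dimension $d\ge2$, the cone of unstable wave vectors can shrink as time passes. A high-frequency mode crossed by the boundary of this cone first grows and is then Landau damped. Its potential is a Gaussian pulse in time, whose amplitude is an arbitrary function of $x$. The pulse leaves behind a diffusion of the resonant particles, which is quadratic in its amplitude. Although the linearized Cauchy problem is not solvable, we show that it becomes solvable once this diffusion is available as a control. A train of pulses can therefore cancel an arbitrary small error, up to an error smaller than any prescribed power of the frequency. An iteration then converges in $C^\infty$.

Several ingredients are classical. Cancelling an error by the self-interaction of oscillations is the idea of Nash \cite{Na}, brought to fluid mechanics by De Lellis and Sz\'ekelyhidi \cite{DS}. Adjusting the amplitudes many times at a fixed frequency is due to K\"all\'en \cite{Ka}. Gaussian quasimodes under a Poisson bracket condition, and the use of growing and decaying waves to break uniqueness, belong to the linear theory; see H\"ormander \cite{Ho60,Ho75}. The diffusion is that of the quasilinear theory of plasmas \cite{DP}. The straightening of characteristics in \eqref{Kg} is taken from \cite{HKR}.

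\bigskip

Section \ref{s-frame} states a solvability criterion and reduces it to a single step of the iteration. This step is carried out in Sections \ref{s-pulses} and \ref{s-control}. The criterion is verified in Section \ref{s-data}.

\section{A framework for solvability}\label{s-frame}

Fix $f_0\in\cX$. For a smooth potential $\vp$, let $f[\vp]$ be the solution of the linear equation \eqref{V}, and set
$$
P(\vp)=\int f[\vp]\,dv-1-\kappa\vp,\qquad \cT=\partial_t+v\cdot\nabla_x-\nabla\vp\cdot\nabla_v .
$$
We have to solve $P(\vp)=0$.

There is a smooth $\vp_*$ such that $P(\vp_*)$ vanishes to infinite order at $t=0$. Indeed, $\partial_t^kf(0)$ involves only $\partial_t^j\vp(0)$ for $j<k$. If $\kappa=1$, \eqref{C} then determines $\partial_t^k\vp(0)$. If $\kappa=0$, we use the identity $\partial_t^2\rho=\dv(\rho\nabla\vp+\dv\int v\otimes v f\,dv)$ to choose $\partial_t^k\vp(0)$, with zero mean, so that $\partial_t^{k+2}\rho(0)=0$. Borel's lemma gives $\vp_*$. Its Taylor coefficients depend continuously on $f_0$, and vanish when $f_0$ is a homogeneous probability density.

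\bigskip

We first make two assumptions on a probability density $\mu(v)$ supported in $|v|<v_*$. Subscripts on $D$ denote derivatives.

\begin{enumerate}
\item[\bf (H.1)] (\emph{Nondegenerate neutral modes}) The profile $\mu$ has neutral modes $\zeta_p=(\tau_p,\xi_p)$, $1\le p\le d$, with $(\xi_p)$ a basis of unit vectors, at which $\Im(\overline{D_\tau}D_\xi)\ne0$.

\item[\bf (H.2)] (\emph{Controllability}) If $|\xi|=1$, $\Im\tau\le0$ and $D[\mu](\tau,\xi)=0$, there is $p$ such that $\xi\ne\pm\xi_p$ and
$$
\mathfrak m_p(\tau,\xi):=(\xi_p\cdot\xi)\int\frac{\delta(\tau_p+\xi_p\cdot v)\,\xi_p\cdot\nabla\mu}{(\tau+\xi\cdot v-i0)^2}\,dv\ne0 .
$$
\end{enumerate}

Let $\Pi_p=\{\tau_p+\xi_p\cdot v=0\}$, and let $e_p$ be the unit vector along $\Im(\overline{D_\tau}D_\xi)$. By homogeneity, $e_p\perp\xi_p$. By the implicit function theorem, the neutral modes near $\zeta_p$ of a profile $g$ near $\mu$ are parametrized by $\xi'\in e_p^\perp$ near $\xi_p$, in the form $(\tilde\tau_p(g,\xi'),\ \xi'+\beta_p(g,\xi')e_p)$.

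Cover $\T^d$ by finitely many balls $\Omega_q=B(x_q,1)$, and fix nonzero $\chi_q\in C_c^\infty(\Omega_q)$ with $\sum\chi_q^2=1$. A pair $\gamma=(p,q)$ is called a \emph{type}. For each type, choose $\eta_\gamma\in e_p^\perp$ close to $\xi_p$. When $f=f[\vp]$ is close to $\mu$, the method of characteristics solves, on $B(x_q,2)$ and with $t$ as a parameter, the eikonal equation
\begin{equation}\label{eik}
e_p\cdot\nabla\sigma_\gamma=\beta_p(f(t,x,\cdot),\nabla'\sigma_\gamma),\qquad
\sigma_\gamma=\eta_\gamma\cdot(x-x_q)\quad\text{on }\{e_p\cdot(x-x_q)=0\}.
\end{equation}
Here $\nabla'$ is the gradient along $e_p^\perp$. We obtain neutral modes $\zeta_\gamma(t,x)=(\tau_\gamma,\xi_\gamma)$ of $f(t,x,\cdot)$, close to $\zeta_p$, with $\xi_\gamma=\nabla\sigma_\gamma$. We write
$$
R_\gamma(t,x,v)=\tau_\gamma+\xi_\gamma\cdot v,\qquad D(t,x,\tau,\xi)=D[f(t,x,\cdot)](\tau,\xi).
$$
If $d=2$, there is only one neutral ray near $\zeta_p$, so the $R_\gamma$ with the same $p$ are positive multiples of each other. We call such types \emph{equivalent}. If $d\ge3$, a type is equivalent only to itself.

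The remaining assumptions concern $\vp=\vp_*$ at $t=0$, and so are conditions on $f_0$ and the $\eta_\gamma$.

\begin{enumerate}
\item[\bf (H.3)] (\emph{Stabilization}) For each $\gamma$ and $x\in\overline\Omega_q$, we have $\mathcal B_\gamma:=\Im(\overline{D_\tau}D_t+\overline{D_\xi}\cdot D_x)<0$ at $\zeta_\gamma$.

\item[\bf (H.4)] (\emph{Crossing of resonances}) If $x\in\overline\Omega_q$, $|v|\le v_*$ and $R_\gamma=0$, then $\cT R_\gamma\ne0$.

\item[\bf (H.5)] (\emph{Transversality}) For each $x$ and $|v|\le v_*$, any pairwise inequivalent types with $x\in\overline\Omega_q$ and $R_\gamma=0$ have linearly independent vectors $\xi_\gamma$.
\end{enumerate}

Assumption {\bf (H.2)} says that resonant diffusion acts on every mode that is not damped. Assumption {\bf (H.3)} says that the neutral modes pass from growth to decay. By {\bf (H.4)}, a particle meets each resonance at most once in a short time; together with {\bf (H.5)}, this will rule out plasma echoes.

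Differentiating $D(t,x,\zeta_\gamma)=0$ in $x$ and in $t$, and using the symmetry of $\nabla^2\sigma_\gamma$, we find
\begin{equation}\label{bracket}
\mathcal B_\gamma=\Im\big(\overline{D_\tau}(D_t+D_\xi\cdot\nabla\tau_\gamma)\big)
=\Im(\overline{D_\tau}D_\xi)\cdot(\nabla\tau_\gamma-\partial_t\xi_\gamma).
\end{equation}

\begin{theorem}\label{t-frame}
Assume {\bf (H.1)}--{\bf (H.2)}. There are a neighborhood $\mathcal V$ of $\mu$ in $\cX$ and $\eps_0>0$ with the following property. If $f_0\in\mathcal V$, $|\eta_\gamma-\xi_p|<\eps_0$, and {\bf (H.3)}--{\bf (H.5)} hold, then assertions 2 and 3 of Theorem \ref{t-main} hold for $f_0$.
\end{theorem}

Fix a Schwartz function $\varrho$ on $\R^{1+d}$, supported in $t\ge0$, with integral one and all higher moments zero (see \cite{Ry}). Put $\varrho_\ell=\ell^{1+d}\varrho(\ell\,\cdot)$. Let $k_*$ be a large integer depending only on $d$, and fix constants $C_k$ such that $\|\varrho_\ell*u\|_{C^k}\le C_k\ell^{k-k_*}\|u\|_{C^{k_*}}$ for $k\ge k_*$ and $\ell\ge1$.

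A \emph{background at scale $\ell$} is a potential $\vp=\vp_*+u$ on $[-T,2T]\times\T^d$ such that $u=0$ for $t\le0$ and
\begin{equation}\label{bg}
\|u\|_{C^k}\le\eps_1C_k\ell^{k-k_*},\qquad k\ge k_*.
\end{equation}
The small numbers $T$ and $\eps_1$ are chosen after $f_0$ and the $\eta_\gamma$.

The constants implied by $\lesssim$ and $O(\cdot)$ may depend on these choices, on fixed exponents, on the number of derivatives, and on the implied constants in the hypotheses. \emph{They never depend on $\ell$ or on the background.} A function is \emph{slow} if its derivatives of order $k$ are $O(\ell^k)$, for all $k\ge0$. It is \emph{negligible} if it is $O(\ell^{-k})$ in $C^k$ for all $k$.

For $k_1\ge1$, the bounds $\|F\|_{C^k}\lesssim\ell^{(k-k_1)_+}$ are preserved by products, compositions, implicit functions and flows of differential equations. This follows from the chain rule and Gronwall's inequality. We may therefore choose $k_*$ so that the following functions are slow, together with their first $2d+20$ derivatives: $f=f[\vp]$, the characteristics (for bounded $v$), $\sigma_\gamma$, $\zeta_\gamma$, and the coefficients of the changes of variables used below. By taking $\mathcal V,\eps_0,T,\eps_1$ small, we make these derivatives as close as we wish to their values \emph{at equilibrium}, that is, for $f=\mu$, $\vp=0$, $\zeta_\gamma=\zeta_p$. We may also assume that $-\mathcal B_\gamma\gtrsim1$ on $[0,T]\times\overline\Omega_q$.

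Theorem \ref{t-frame} follows from the next proposition, which is proved in Section \ref{s-concl}.

\begin{proposition}\label{p-step}
There are integers $b,N_0$, depending only on $d$, such that the following holds. Let $N\ge N_0$, $N'>0$ and $A=\ell^{-N}$. Let $\vp$ be a background at scale $\ell$. Let $e$ be a real function on $[0,T]\times\T^d$, supported in $t\ge1/\ell$, with $A^{-2}e$ slow, and with zero mean in $x$ if $\kappa=0$. For $\ell$ large, there is a smooth real $\psi$, supported in $t\ge1/\ell$, such that on $[0,T]\times\T^d$
$$
|P(\vp+\psi)-P(\vp)-e|\lesssim\ell^{-N'},\qquad
\|\psi\|_{C^k}\lesssim A\ell^{1+4bk},\qquad
\sup_{t\le2/\ell}\osc_x\psi(t,\cdot)\gtrsim A .
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t-frame}]
We may assume that $N_0\ge4bk_*+5$. Put $\ell_{n+1}=\ell_n^{8b}$, $T_0=10/\ell_0$ and $T_{n+1}=T_n-1/\ell_n$. We construct integers $N_n\ge N_0$ and backgrounds $\vp_n$ at scale $\ell_n$ such that
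\begin{equation}\label{ind}
\vp_n=\vp_*\ \text{ for }t\le2/\ell_n,\qquad |P(\vp_n)|\le\ell_n^{-5N_n}\ \text{ on }[0,T_n].
\end{equation}
For $\ell_0$ large, $\vp_0=\vp_*$ satisfies \eqref{ind}, and we have $T_0\le T/2$ and $\sum\ell_n^{-1}\le\eps_1$.

Given $\vp_n$, choose either $A_n=\ell_n^{-N_n}$ or $A_n=\ell_n^{-2N_n}$. Let $\chi(t)$ be a slow cutoff supported in $[1/\ell_n,T_n]$ and equal to one on $[2/\ell_n,T_{n+1}]$. Set $e=-\chi P(\vp_n)$. This function is slow, so interpolation with \eqref{ind} shows that $A_n^{-2}e$ is slow. If $\kappa=0$, it has zero mean by conservation of mass.

Let $\psi$ be given by Proposition \ref{p-step}, with $N'=41b(N_n+1)$. Let $\tilde\psi$ be its product with a fixed cutoff equal to one for $t\le T/2$ and to zero for $t\ge T$. Define
$$
\psi_n=\varrho_{\ell_{n+1}}*\tilde\psi,\qquad\vp_{n+1}=\vp_n+\psi_n .
$$
The function $\psi_n$ is supported in $t\ge1/\ell_n$. Since the moments of $\varrho$ vanish, $\psi_n-\tilde\psi$ is negligible. On $[0,T_{n+1}]$, the function $(1-\chi)P(\vp_n)$ is supported in $t\le2/\ell_n$, where $P(\vp_n)=P(\vp_*)$ is negligible. Hence there is a threshold $\Lambda(N_n)$, independent of $n$ and of all previous choices, such that $\ell_n\ge\Lambda(N_n)$ implies
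$$
|P(\vp_{n+1})|\le\ell_{n+1}^{-5(N_n+1)}\ \text{ on }[0,T_{n+1}],\qquad
\|\tilde\psi\|_{C^{k_*}}\le\ell_n^{-1},
$$
$$
|\tilde\psi|\le A_n\ell_n^2,\qquad \sup_{t\le2/\ell_n}\osc_x\psi_n\ge2A_n/\ell_n .
$$
Summing the second bound over the stages gives \eqref{bg} for $\vp_{n+1}$.

Take $\ell_0\ge\Lambda(N_0)$. Set $N_{n+1}=N_n+1$ if $\ell_{n+1}\ge\Lambda(N_n+1)$, and $N_{n+1}=N_n$ otherwise. The induction then continues indefinitely, and $N_n\to\infty$. We have $\|\psi_n\|_{C^k}\le C_k'\ell_n^{8bk+2-N_n}$, where $C_k'$ depends only on $k$ and $\varrho$. Thus $\vp_n$ converges in $C^\infty$ to a potential $\vp$ with $P(\vp)=0$ on $[0,8/\ell_0]$, and $(f[\vp],\vp)$ is a solution.

The sequences $\ell_n$ and $N_n$ do not depend on the choices of the $A_n$. On $t\le2/\ell_n$, the $\psi_m$ with $m<n$ vanish, and those with $m>n$ have sum $O(\ell_{n+1}^{2-N_n})$. Therefore, for large $n$,
$$
A_n/\ell_n\le\sup_{t\le2/\ell_n}\osc_x(\vp-\vp_*)\le A_n\ell_n^3 .
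$$
So the restriction of $\nabla\vp$ to any $[0,T']$ determines all but finitely many $A_n$. Since $\rho>0$, the momentum equation shows that $f$ determines $\nabla\vp$. There is a continuum of binary sequences modulo finite changes, and assertion 3 follows.
\end{proof}

\section{Neutral pulses}\label{s-pulses}

In this section and the next, $\vp$ is a background at scale $\ell$ and $f=f[\vp]$. We denote by $(X(s),V(s))$ the characteristic which passes through $(x,v)$ at time $t$. \emph{The letter $C$ in an exponent denotes a number depending only on $d$.} In particular it does not depend on $b$, which is fixed afterwards, large compared with all such exponents of $\ell$.

\subsection{Scales and function classes}

We set
$$
\nu=\ell^3,\qquad\Delta=\ell^{-b},\qquad h=\Delta^2,\qquad\lambda=h^{-2},\qquad w=\ell h,\qquad\omega=\lambda w=\ell/h .
$$
The pulses have frequency $\lambda$ and duration $h$. They are centered at the times $t_j=1/\ell+j\Delta\le T-\Delta$, $j\ge1$. The sets $\{|t-t_j|\lesssim w\}$ are called \emph{windows}; they are disjoint for large $\ell$. Let $n_*$ be the number of types, and assign types $\gamma(j)=(p(j),q(j))$ to the windows cyclically. With $\gamma=\gamma(j)$, put
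$$
S_j(t,x)=\sigma_\gamma(t_j,x)+(t-t_j)\tau_\gamma(t_j,x),
$$
so that $dS_j=\zeta_\gamma$ at $t=t_j$.

Let $A$ be a power of $\ell$. The class $\cM(A)$ of \emph{mean} functions consists of the $u$ on $[0,T]\times\T^d$ which are supported in $t\ge1/\ell$ and satisfy
$$
|\partial_t^a\partial_x^\beta u|\lesssim A\,\omega^a\nu^{|\beta|}\qquad\text{for all }a,\beta .
$$
A \emph{harmonic} of size $A$ is a function $e^{in\lambda S_j}u$, with $n\in\mathbb Z\setminus0$, where $u\in\cM(A)$ is supported within distance $O(w)$ of $\{t_j\}\times\supp\chi_{q(j)}$. The class $\cO(A)$ consists of the sums $\sum_j\sum_{0<|n|\lesssim1}e^{in\lambda S_j}u_{j,n}$ of harmonics of size $A$ with $u_{j,-n}=\overline{u_{j,n}}$.

By interpolation, if $u\in\cM(\ell^k)$ for some $k$ and $|u|\lesssim A$, then $u\in\cM(A\ell^\epsilon)$ for every $\epsilon>0$. We shall also use the weak norm
$$
\|u\|_*=\sup_t\ \sup\big\{|\langle u(t),\vartheta\rangle|:\ \|\vartheta\|_{C^{10}(\T^d)}\le1\big\}.
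$$
The spatial frequencies of a mean function beyond $\ell\nu$ are negligible. Summing the other Fourier coefficients and interpolating, we get
\begin{equation}\label{weak}
u\in\cM(\ell^k),\quad\|u\|_*\lesssim A\qquad\Longrightarrow\qquad u\in\cM(A\ell^{4d+41}).
\end{equation}

Given $\psi^1,\dots,\psi^m$, start from $F_0=f$ and solve $\cT F_l=\nabla\psi^{m+1-l}\cdot\nabla_vF_{l-1}$ with zero initial data, for $1\le l\le m$. The multilinear maps
$$
Q_m(\psi^1,\dots,\psi^m)=\int F_m\,dv
$$
are the terms of the Taylor expansion of the density at $\vp$. We write $\cK=Q_1$, so that $L=\cK-\kappa$ is the linearization of $P$.

\subsection{Absence of echoes}

The next lemma shows that the interactions preserve the classes. Its two main points are that a past pulse never oscillates again in the density, and that the spatial frequency $\nu$ does not increase.

\begin{lemma}\label{l-echo}
Let each of $\psi^1,\dots,\psi^m$ be a mean function or a harmonic, of size one. Let $\bar n_j$ be the sum of the integers $n$ of the harmonics attached to the window $j$, and let $\cJ=\{j:\bar n_j\ne0\}$. Then $Q_m(\psi^1,\dots,\psi^m)$ is:
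\begin{enumerate}
\item an element of $\cM(\lambda^{3m})$, if $\cJ=\emptyset$;
\item a harmonic $e^{i\bar n_j\lambda S_j}u$ of size $\lambda^{3m}$ plus a negligible function, if $\cJ=\{j\}$;
\item negligible, otherwise.
\end{enumerate}
Consequently, up to negligible functions, $Q_m$ maps $\prod_l(\cO+\cM)(A_l)$ into $(\cO+\cM)(\lambda^{4m}\prod_lA_l)$.
\end{lemma}

\begin{proof}
The last assertion follows from the others, as there are fewer than $\lambda$ windows.

\smallskip\noindent\emph{Step 1: localization.}
Write $R_\gamma(s)=R_\gamma(s,X(s),V(s))$ for $s\in[-T,2T]$. By {\bf (H.4)}, {\bf (H.5)} and compactness, we can cover $\T^d\times\{|v|\le v_*\}$ by finitely many small balls $O$, with centers $(x_O,v_O)$, which have the following properties once $T$ and $\eps_1$ are small.

The balls cover the support of $f(t)$. If a characteristic through $O$ comes within $O(w)$ of $\supp\chi_q$, then all characteristics through $O$ stay above $\Omega_q$. In that case each type $\gamma=(p,q)$ is either
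$$
\emph{non-resonant: }\ |R_\gamma(s)|\gtrsim1,\qquad\text{or}\qquad\emph{resonant: }\ |\partial_sR_\gamma(s)|\gtrsim1,
$$
for all $(x,v)\in O$ and all $s$. The vectors $\xi_\gamma(0,x_O)$ of inequivalent resonant types are linearly independent. Finally, $\nabla_vR_\gamma(s)$ and $(s-t)^{-1}(\partial_vX(s))^T\xi_\gamma(s,X(s))$ are so close to $\xi_\gamma(0,x_O)$ that they remain uniformly independent, even when evaluated at different times for different types.

By Duhamel's formula, the chain rule and a partition of unity, $Q_m$ is a finite sum of terms $\lambda^{3m}I$, where
$$
I(t,x)=\int\!\!\int_{0<s_m<\dots<s_1<t}e^{i\lambda\Phi}\,\mathsf a\,ds\,dv,\qquad
\Phi=\sum_{l=1}^m n_lS_{j_l}(s_l,X(s_l)).
$$
Here $n_l=0$ for a mean factor. The amplitude $\mathsf a(t,x,v,s)$ is bounded. Each derivative in $(x,v)$ costs at most $\nu$, and each derivative in $(t,s)$ at most $\omega$. It is supported where $(x,v)\in O$, $s_l\ge1/\ell$, and $|s_l-t_{j_l}|\le K_0w$ if $n_l\ne0$, for some constant $K_0$. We call such amplitudes \emph{admissible}. With $R_j=R_{\gamma(j)}(t_j)$, Taylor's formula gives
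\begin{equation}\label{phase}
S_j(s,X(s))=S_j(t_j,X(t_j))+(s-t_j)R_j+(s-t_j)^2\times\text{slow}.
\end{equation}

\smallskip\noindent\emph{Step 2: past windows.}
We claim that, for a large constant $K_1$, $I$ is negligible at the times $t$ for which
$$
\cJ'=\{j\in\cJ:\ t\ge t_j+K_1w\}
$$
is not empty. All derivatives of $I$ are polynomially bounded in $\ell$, so it is enough to bound $|I|$.

Suppose first that $\cJ'$ contains a window of non-resonant type, or two windows of equivalent types. Then, for each $v$, some $j\in\cJ'$ has $|R_j|\gtrsim\Delta$. Let $\hat\chi_j$ be a cutoff at scale $w$, equal to one on the window $j$ and to zero near $t$. The vector field $\sum_l\hat\chi_j(s_l)\partial_{s_l}$ is tangent to the faces of the simplex, and it maps $\Phi$ to $\bar n_jR_j+O(w)$. Each integration by parts along this field gains a factor $\omega/(\lambda\Delta)=\ell\Delta$.

Otherwise, the types in $\cJ'$ are resonant and pairwise inequivalent. Let $\bar t=\max_{\cJ'}(t-t_j)$. By \eqref{phase},
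$$
\nabla_v\Phi=\sum_{j\in\cJ}\bar n_j(\partial_vX(t_j))^T\xi_{\gamma(j)}(t_j,X(t_j))+O(w),
$$
with a constant independent of $K_1$. By Step 1, the sum over $\cJ'$ has length $\gtrsim\bar t\ge K_1w$. If $I\ne0$, there is at most one other $j\in\cJ$. It contributes $O(K_1w)$, and its presence forces $\bar t\ge\Delta/2$. Hence $|\nabla_v\Phi|\gtrsim\bar t$ if $K_1$ is large. Also $|\partial_v^\beta\Phi|\lesssim\bar t\,\ell^{|\beta|}$ for $\beta\ne0$. Each integration by parts in $v$ gains $\nu/(\lambda\bar t)\lesssim\nu/\omega$.

This proves the claim. Since $I$ vanishes before the last window involved, assertion 3 follows. In case 2, we may restrict to $|t-t_j|\le2K_1w$.

\smallskip\noindent\emph{Step 3: time derivatives.}
In case 2, multiply $I$ by $e^{-i\bar n_j\lambda S_j(t,x)}$. This adds to $\Phi$ a term with $s_0=t$ and $n_0=-\bar n_j$. In both remaining cases, the $n_l$ now sum to zero in each window. As $\lambda w^2\ell=\nu$, the quadratic terms of \eqref{phase} can be absorbed in the admissible amplitude. The phase becomes
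$$
\Psi=\sum_jR_j\sum_{l:\,j_l=j}n_l(s_l-t_j'),
$$
where the numbers $t'_j$ are arbitrary.

A time derivative of the integral is obtained by applying $\partial_t+\sum_{l\ge1}\partial_{s_l}$ to the integrand. This field annihilates the inner sums in $\Psi$, which are $O(w)$. The result is $\omega$ times an integral of the same form.

\smallskip\noindent\emph{Step 4: space derivatives.}
Let $\partial$ be a derivative in $x$. We claim that there is a slow vector $\mathbf B(t,x,v)$ such that, for all windows involved,
\begin{equation}\label{tangent}
(\partial+\mathbf B\cdot\nabla_v)R_j=z_jR_j,\qquad z_j\text{ slow}.
\end{equation}
This is automatic for non-resonant types. For a resonant type, let $t^*_\gamma(t,x,v)$ be the zero of $R_\gamma(\cdot)$ in $(-T,2T)$, when it exists. Multiplying it by a cutoff of $t_\gamma^*$, we obtain a slow function $s_\gamma$ on $O$, with values in $(-T,2T)$, which equals $t_\gamma^*$ when the latter lies in a neighborhood of $[-T/2,3T/2]$. Take one resonant type in each equivalence class. By Step 1, the linear system
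$$
\big[(\partial+\mathbf B\cdot\nabla_v)R_\gamma(s)\big]_{s=s_\gamma}=0
$$
has a slow solution $\mathbf B$. Where $s_\gamma=t^*_\gamma$, both $(\partial+\mathbf B\cdot\nabla_v)R_\gamma(s)$ and $R_\gamma(s)$ vanish at $s=t_\gamma^*$. Their quotient is slow, since $|\partial_sR_\gamma|\gtrsim1$. Elsewhere, $|R_\gamma(s)|\gtrsim1$ on $[0,T]$. This proves \eqref{tangent}.

Fix $t$. Take cutoffs $\hat\chi_j$ at scale $w$, equal to one on $|s-t_j|\le2K_1w$. Choose $t_j'=t$ if $t\in\supp\hat\chi_j$, and $t_j'=t_j$ otherwise. Define
$$
Y=\partial+\mathbf B\cdot\nabla_v+\sum_{l\ge1}z(s_l)\partial_{s_l},\qquad z(s)=-\sum_jz_j\hat\chi_j(s)(s-t'_j).
$$
Since $z(0)=z(t)=0$, this field is tangent to the faces of the simplex. By \eqref{tangent}, $Y\Psi=0$ on the support of $\mathsf a$. Therefore
$$
\partial\iint e^{i\lambda\Psi}\mathsf a\,ds\,dv=\iint e^{i\lambda\Psi}(Y\mathsf a+\mathsf a\dv Y)\,ds\,dv .
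$$
We have $|z|\lesssim w$ and $w\omega=\ell^2$, so the new amplitude is $\nu$ times an admissible one. Iterating Steps 3 and 4 gives all the required bounds. The conditions on the supports follow from causality and the bound on the velocities.
\end{proof}

\subsection{The linearized operator on harmonics}

Let $F_1$ solve $\cT F_1=\nabla\psi\cdot\nabla_vf$ with zero initial data. For a weight $g(v)$, put $\cK^g\psi=\int gF_1\,dv$. In Duhamel's formula we take $(x-X(t-r))/r$ as the new velocity variable, and obtain
\begin{equation}\label{Kg}
\cK^g\psi(t,x)=\int_0^t\!\!\int\nabla\psi(t-r,x-rv)\cdot G^g(t,r,x,v)\,dv\,dr .
\end{equation}
The kernel $G^g$ has bounded support in $v$, and equals $g\nabla_vf(t,x,v)$ at $r=0$.

\begin{lemma}\label{l-symbol}
Let $e^{in\lambda S_j}u$ be a harmonic of size $A$, with $n>0$. For $|t-t_j|\lesssim w$,
$$
\cK^g(e^{in\lambda S_j}u)=e^{in\lambda S_j}\Big(D^gu+\frac{D^g_\tau}{in\lambda}\partial_tu+O(Ah^2\ell^C\|g\|_{C^5})\Big),\qquad
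D^g=\int\frac{g\,\xi\cdot\nabla_vf}{\tau+\xi\cdot v-i0}\,dv,
$$
where $D^g$ and $D^g_\tau$ are evaluated at $(\tau,\xi)=dS_j(t,x)$.
\end{lemma}

\begin{proof}
Set $r=y/(n\lambda)$ in \eqref{Kg}, and write
$$
S_j(t-r,x-rv)=S_j(t,x)-r(\tau+\xi\cdot v)+r^2\times\text{slow}.
$$
Dividing by $e^{in\lambda S_j}$, we get an integral $\int_0^\infty\!\int e^{-iy(\tau+\xi\cdot v)}H(y,v)\,dv\,dy$. The two explicit terms in the statement are the same integral with
$$
H_0=i\,(u-r\partial_tu)(t,x)\,g\,\xi\cdot\nabla_vf
$$
in place of $H$.

For $r\lesssim w$, each of $\lambda r^2$, $\omega^2r^2$, $\nu r$ and $\nu/\lambda$ is $O(h^2\ell^C\langle y\rangle^2)$, and $\lambda r^2\lesssim\ell^2$. Taylor's formula gives
$$
\|H-H_0\|_{C^4_v}\lesssim Ah^2\ell^C\langle y\rangle^2\|g\|_{C^5}.
$$
For larger $r$, we have $H=0$ and $hy\ge1$, so the same bound holds. Four integrations by parts in $v$ produce a factor $\langle y\rangle^{-4}$, and the lemma follows.
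\end{proof}

Take $g=1$. Since $\zeta_\gamma$ is neutral, $D(t,x,dS_j)=(t-t_j)(D_t+D_\xi\cdot\nabla\tau_\gamma)+O(w^2)$. Thus
\begin{equation}\label{model}
L(e^{in\lambda S_j}u)=e^{in\lambda S_j}\Big(\frac{D_\tau}{in\lambda}\big(\partial_t+n\lambda c_j(t-t_j)\big)u+O(Ah^2\ell^C)\Big),
\qquad c_j(x)=i\,\frac{D_t+D_\xi\cdot\nabla\tau_\gamma}{D_\tau},
\end{equation}
with coefficients now evaluated at $(t_j,x,\zeta_\gamma(t_j,x))$. By \eqref{bracket} and {\bf (H.3)},
$$
\Re c_j=-\mathcal B_\gamma/|D_\tau|^2\gtrsim1 .
$$
By Lemma \ref{l-echo} and interpolation, the remainder in \eqref{model} is a harmonic of size $Ah^2\ell^C$, plus a function which is negligible on the whole of $[0,T]\times\T^d$.

Let $G_j$ be the Gaussian $\exp(-\lambda c_j(t-t_j)^2/2)$, cut off smoothly between $|t-t_j|=w$ and $|t-t_j|=2w$.

\begin{lemma}\label{l-pulse}
Fix $k>0$. The following statements hold up to negligible functions.
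\begin{enumerate}
\item For $e\in\cO(A)$, there is $\psi\in\cO(A\omega)$ with $L\psi-e\in\cO(A\ell^{-k})$.
\item Let $a_j(x)$ be real functions supported in $\supp\chi_{q(j)}$, with $|\partial^\beta a_j|\lesssim A\nu^{|\beta|}$. There is $W[a]\in\cO(A)$ such that
$$
LW[a]\in\cO(A\ell^{-k}),\qquad W[a]-2\Re\sum_ja_jG_je^{i\lambda S_j}\in\cO(Ah\ell^C).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_{j,n}$, $n>0$, be an amplitude of $e$, supported in $|t-t_j|\le K_0w$. Put
$$
u_{j,n}(t,x)=\frac{in\lambda}{D_\tau}\int_{t_j}^t\exp\Big(-\frac{n\lambda c_j}2\big((t-t_j)^2-(s-t_j)^2\big)\Big)e_{j,n}(s,x)\,ds .
$$
The exponential has modulus at most one, so $|u_{j,n}|\lesssim A\omega$. In the window, an $x$-derivative costs at most $\lambda w^2\ell=\nu$. By the differential equation, a $t$-derivative costs at most $\omega$. For $|t-t_j|\ge(K_0+1)w$, the exponential is $O(e^{-c\ell^2})$ with $c>0$, and we cut $u_{j,n}$ off there.

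Adding complex conjugates and using \eqref{model}, we have solved $L\psi=e$ up to an error in $\cO(Ah\ell^C)\subset\cO(A/\ell)$. Finitely many repetitions prove assertion 1.

By \eqref{model}, $L$ maps $2\Re\sum a_jG_je^{i\lambda S_j}$ into $\cO(Ah^2\ell^C)$. Assertion 2 follows by correcting this error with assertion 1.
\end{proof}

\subsection{Quasilinear diffusion}

Fix $t$ and a real test function $\vartheta$. Let $\Theta_s(x,v)$ be the value of $\vartheta$ at the position, at time $t$, of the particle which is at $(x,v)$ at time $s$. Note that $\nabla_v\Theta_s=(t-s)\nabla\vartheta+O((t-s)^2)$. If $\cT F=\dv_v\mathbf F$ with zero initial data, then
\begin{equation}\label{dual}
\Big\langle\int F(t)\,dv,\vartheta\Big\rangle=-\int_0^t\!\!\iint\mathbf F\cdot\nabla_v\Theta_s\,dx\,dv\,ds .
\end{equation}
For $\theta(x)$ supported in $\Omega_q$ and $s\le t$, define $M_\gamma(t,s)\theta$ by
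\begin{equation}\label{kick}
\langle M_\gamma(t,s)\theta,\vartheta\rangle=-\iint\theta\,\delta(R_\gamma)\,(\xi_\gamma\cdot\nabla_vf)(\xi_\gamma\cdot\nabla_v\Theta_s)\,dx\,dv,
\end{equation}
with coefficients taken at time $s$. Set $M_\gamma(t,s)=0$ for $s>t$. The quantity \eqref{kick} is Lipschitz in $(t,s)$, with norm $O(\|\theta\|_{L^\infty}\|\vartheta\|_{C^{10}})$.

For $\psi,\psi'$ in the classes $\cO$, let $\bar Q(\psi,\psi')$ be the mean part of $\frac12(Q_2(\psi,\psi')+Q_2(\psi',\psi))$. It is the sum of the terms coming from opposite harmonics in the same window.

\begin{lemma}\label{l-ql}
Let $\psi\in\cO(A)$ and $\psi'\in\cO(A')$ have amplitudes $u_{j,n}$ and $u'_{j,n}$. Then
\begin{equation}\label{ql}
\Big\|\bar Q(\psi,\psi')-\sum_jM_{\gamma(j)}(\cdot,t_j)\theta_j\Big\|_*\lesssim\frac{AA'\ell^C}{\Delta},\qquad
\theta_j=\pi\lambda\sum_n|n|\int u_{j,n}u'_{j,-n}\,dt .
\end{equation}
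In particular, $\|\bar Q(\psi,\psi')\|_*\lesssim AA'\ell/(h\Delta)$. For $\psi=W[a]$ and $\psi'=W[a']$, estimate \eqref{ql} holds with
$$
\theta_j=h^{-1}\Gamma_ja_ja_j',\qquad\Gamma_j=2\pi(\pi/\Re c_j)^{1/2}.
$$
\end{lemma}

\begin{proof}
Consider one pair $\psi_+=e^{in\lambda S_j}u$, $\psi_-=e^{-in\lambda S_j}u'$, with $n>0$, and let $\|\vartheta\|_{C^{10}}\le1$. By \eqref{dual},
$$
\langle Q_2(\psi_-,\psi_+)(t),\vartheta\rangle=-\int_0^t\!\!\int\nabla\psi_-\cdot(\cK^g\psi_+)(s,x)\,dx\,ds,\qquad g=\nabla_v\Theta_s(x,\cdot).
$$
We apply Lemma \ref{l-symbol}, keep only its first term, and freeze the coefficients at $t_j$. The error is $O(AA'\lambda w\,h\ell^C)=O(AA'\ell^C)$. The main term is
$$
in\lambda\iint\Big(\int_0^tuu'\,ds\Big)\frac{(\xi_\gamma\cdot\nabla_vf)(\xi_\gamma\cdot\nabla_v\Theta_{t_j})}{R_\gamma-i0}\,dx\,dv .
$$
By complex conjugation, $Q_2(\psi_+,\psi_-)$ gives the same expression with $-n$ and $R_\gamma+i0$. Now $(R-i0)^{-1}-(R+i0)^{-1}=2\pi i\,\delta(R)$. So the half sum is the right side of \eqref{kick}, with $s=t_j$ and $\theta=\pi\lambda n\int_0^tuu'\,ds$.

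If $t$ lies outside the window, this is the claimed term. If $t$ lies in the window, then $\nabla_v\Theta_{t_j}=O(w)$, and both this term and the claimed one are $O(AA'\lambda w^2)=O(AA'\ell^2)$. Summing over the $O(1/\Delta)$ windows proves \eqref{ql}.

The remaining assertions follow from the bound $|\theta_j|\lesssim AA'\omega$, Lemma \ref{l-pulse}, and the value of the Gaussian integral $\int|G_j|^2dt$.
\end{proof}

\section{Control of the growing modes}\label{s-control}

The sums in \eqref{ql} will be Riemann sums for the operators
$$
M_p\theta(t)=\sum_q\int_0^tM_{(p,q)}(t,s)\big(\chi_q^2\theta(s)\big)\,ds .
$$
By \eqref{dual}, $M_p\theta$ is the density generated by the flux $\mathbf F=\sum_q\chi_q^2\,\theta\,\delta(R_\gamma)(\xi_\gamma\cdot\nabla_vf)\xi_\gamma$. In this section we solve
\begin{equation}\label{control}
L\psi+\sum_{p=1}^dM_p\theta_p=e ,
\end{equation}
and then prove Proposition \ref{p-step}.

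\subsection{A causal right inverse}

If $\kappa=1$, let $\cN$ be the identity. If $\kappa=0$, let $\cN=(1+|\nabla|^{-1}\partial_t)^2$, acting on functions with zero mean. In the latter case, the conservation laws for $\cT F=\dv_v\mathbf F$ give, with $\rho_F=\int F\,dv$,
\begin{equation}\label{moments}
\cN\rho_F=\rho_F-2|\nabla|^{-1}\dv\int vF\,dv+|\nabla|^{-2}\dv\Big(\dv\int v\otimes vF\,dv+\rho_F\nabla\vp+\int\mathbf F\,dv\Big).
\end{equation}
For $L\psi$, we have $\int\mathbf F\,dv=\rho\nabla\psi$. For $M_p\theta$, we have $\int\mathbf F\,dv=0$, because $\pi\int\delta(R_\gamma)\xi_\gamma\cdot\nabla_vf\,dv=\Im D=0$.

We use the seminorms $\|e\|_m=\sum_{k\in\mathbb Z^d}|k|^m\sup_t|\hat e(t,k)|$.

\begin{lemma}\label{l-inverse}
Let $e$ vanish for $t<1/\ell$, have zero mean if $\kappa=0$, and satisfy $\|\cN e\|_m\lesssim B\nu^m$ for all $m\ge0$. Then \eqref{control} has a solution which vanishes for $t<1/\ell$ and satisfies
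$$
\|\psi\|_m+\|\theta_p\|_m+\|\partial_t\theta_p\|_m\lesssim B\ell^C\nu^m,\qquad
|\theta_p|\le C_\mu(\|\cN e\|_0+\|\cN e\|_1).
$$
The constant $C_\mu$ depends only on the equilibrium and the modes $\zeta_p$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equilibrium.}
Let $\mathcal W=\mathbb C\delta_0\oplus L^1(\R_+)$ be the convolution algebra. Its characters are the evaluations of the Laplace transform $\int_0^\infty e^{-i\tau t}(\cdot)\,dt$ at the points of $\{\Im\tau\le0\}\cup\{\infty\}$; see \cite{GRS}. Hence finitely many elements whose transforms have no common zero generate the unit ideal.

At equilibrium, consider the Fourier mode $k=|k|\xi\ne0$, with time variable $|k|t$. By \eqref{Kg}, \eqref{kick} and \eqref{moments}, the operator $\cN L$ is the convolution with an element $\mathfrak d_\xi\in-\delta_0+L^1$. For $\xi\ne\pm\xi_p$, the operator $|k|\cN M_p$ is the convolution with an element $\mathfrak n_{p,\xi}\in L^1$. These elements depend continuously on $\xi$, and their transforms are
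$$
(1+i\tau)^{2-2\kappa}D[\mu](\tau,\xi),\qquad -i(1+i\tau)^{2-2\kappa}\mathfrak m_p(\tau,\xi).
$$
By {\bf (H.2)}, for each $\xi$ there are $\mathfrak a,\mathfrak b_p\in\mathcal W$, with $\mathfrak b_p=0$ if $\xi=\pm\xi_p$, such that $\mathfrak d_\xi*\mathfrak a+\sum\mathfrak n_{p,\xi}*\mathfrak b_p=\delta_0$.

Since $\mathfrak n_{p,\xi}\in L^1$, we may replace $\mathfrak b_p$ by a function in $C_c^\infty(0,\infty)$ at the cost of a small error. The same choice then works for nearby $\xi$. By compactness of the sphere, finitely many choices suffice to ensure, for all $\xi$,
$$
\Big\|\mathfrak d_\xi*\mathfrak a+\sum_p\mathfrak n_{p,\xi}*\mathfrak b_p-\delta_0\Big\|_{\mathcal W}\le\frac14,
$$
with $\mathfrak b_p=0$ when $\xi$ is in a fixed neighborhood of $\pm\xi_p$.

Define operators $\mathsf A$ and $\mathsf B_p$ on the mode $k$ as the convolutions, in the variable $|k|t$, with $\mathfrak a$ and $|k|\mathfrak b_p$. On the mode $k=0$, set $\mathsf A=-1$ and $\mathsf B_p=0$. These operators are causal, and
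\begin{equation}\label{AB}
\|\mathsf Ay\|_m\le C_\mu\|y\|_m,\qquad\|\mathsf B_py\|_m\le C_\mu\|y\|_{m+1},\qquad\|\partial_t\mathsf B_py\|_m\le C_\mu\|y\|_{m+2}.
\end{equation}

\smallskip\noindent\emph{Step 2: perturbation.}
Let $g$ be a polynomial of degree at most two. Let $M^g_p\theta$ be the moment against $g$ of the distribution $F$ whose density is $M_p\theta$. It is given by \eqref{kick}, with $\Theta_s$ multiplied by the value of $g$ at the final velocity. Parametrize $\{R_\gamma=0\}$ as a graph over $v'\in\Pi_p$. For fixed $v'$, take the position at time $t$ as the new space variable. Then $M_p^g\theta$ is a sum over $q$ of terms
$$
\int_0^t\!\!\int_{\Pi_p}\big[\mathsf b_0\,\theta(s,x-(t-s)U)+(t-s)\,\mathsf b_1\cdot\nabla\theta(s,x-(t-s)U)\big]\,dv'\,ds .
$$
Here $\mathsf b_0,\mathsf b_1,U$ are slow functions of $(t,s,x,v')$, the first two have bounded support in $v'$, and $U=v'$ at equilibrium.

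Both $\cK^g$ and $M_p^g$ map $y(t)e^{ik\cdot x}$ to $e^{ik\cdot x}\int_0^t\mathsf k(t,s,x,k)y(s)\,ds$, for suitable kernels $\mathsf k$. Integration by parts in $v$, respectively $v'$, gives
$$
|\partial_x^\beta\mathsf k|\lesssim\ell^{2|\beta|+4}\frac{|k|}{\langle(t-s)k\rangle^2}\quad\text{for }\cK^g,\qquad\quad
|\partial_x^\beta\mathsf k|\lesssim\frac{\ell^{2|\beta|+4}}{\langle(t-s)k\rangle^2}\quad\text{for }M^g_p .
$$
The second bound is asserted only for $k=0$ and for the modes on which $\mathsf B_p\ne0$. For these, $|\nabla_{v'}(k\cdot U)|\gtrsim|k|$. Each $x$-derivative of the phase brings a factor $(t-s)|k|$, which one more integration by parts removes.

For $|\beta|\le d+3$, the difference between $\mathsf k$ and its value at equilibrium obeys the same bounds, with an arbitrarily small constant in place of the implied constant and the power of $\ell$. To see this, join $G^g$ and $(\mathsf b_0,\mathsf b_1,U)$ to their equilibrium values by a segment, and differentiate along it. The required closeness depends only on the equilibrium and on the $\chi_q$.

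The multipliers in \eqref{moments} are bounded, and $\nabla\vp$ and $\rho-1$ are slow and small. For the term $|\nabla|^{-2}\dv((\rho-1)\nabla\psi)$, we use $|k|/|k+k'|\le1+|k'|$. Expanding the kernels in Fourier series in $x$, we conclude that
$$
\mathsf R=\mathrm{Id}-\cN\Big(L\mathsf A+\sum_pM_p\mathsf B_p\Big)
$$
maps the mode $k$ to the mode $k+k'$ with an $L^\infty_t$ operator norm at most $\varpi(k')$, where
$$
\sum(1+|k'|)\varpi(k')\le\frac12,\qquad\sum|k'|^m\varpi(k')\lesssim\ell^C\nu^m .
$$

\smallskip\noindent\emph{Step 3: Neumann series.}
The operator $\mathsf R$ has norm at most $\frac12$ for $\|\cdot\|_0$ and for $\|\cdot\|_0+\|\cdot\|_1$. Since $|k+k'|^m\le\frac32|k|^m+O(|k'|^m)$, we also have
$$
\|\mathsf Ry\|_m\le\tfrac34\|y\|_m+O(\ell^C\nu^m)\|y\|_0 .
$$
Therefore $y=\sum_{n\ge0}\mathsf R^n\cN e$ converges for every $m$, and $\|y\|_m\lesssim B\ell^C\nu^m$. Set $\psi=\mathsf Ay$ and $\theta_p=\mathsf B_py$. The bounds follow from \eqref{AB}. Equation \eqref{control} holds because $\cN$ is injective on functions vanishing for $t<1/\ell$. If $e$ is real, we take real parts.
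\end{proof}

We need two variants. The first handles errors with time frequency $\omega$, without losing powers of $\omega$ in the controls. The second provides \emph{positive} controls with no net effect. These are needed because the intensity of a pulse is a square.

\begin{lemma}\label{l-mean}
\begin{enumerate}
\item Let $e\in\cM(B)$, with zero mean if $\kappa=0$. There are $\psi\in\cM(B\lambda^2)$ and $\theta_p$, vanishing for $t<1/\ell$, such that
\begin{equation}\label{theta}
|\partial_x^\beta\theta_p|+|\partial_t\partial_x^\beta\theta_p|\lesssim B\ell^C\nu^{|\beta|}\quad\text{for }t>1/\ell,
\end{equation}
and $\|L\psi+\sum M_p\theta_p-e\|_*\lesssim B\ell^{-4d-42}$.
\item There are $\psi^0\in\cM(\lambda^2)$ and $\theta_p^0$, vanishing for $t<1/\ell$ and satisfying \eqref{theta} with $B=1$, such that $\frac12\le\theta_p^0\le\frac32$ for $t\ge1/\ell$ and $\|L\psi^0+\sum M_p\theta^0_p\|_*\lesssim h\ell^C$.
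\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dual},
$$
\langle\cK\psi(t),\vartheta\rangle=\int_0^t\langle\psi(s),\mathsf h(t,s)\rangle\,ds,\qquad\mathsf h(t,s)=\dv\int f(s)\nabla_v\Theta_s\,dv .
$$
At $s=t$, we have $\mathsf h=0$ and $\partial_s\mathsf h=-\dv(\rho\nabla\vartheta)$. For $y$ vanishing near $t=0$, one and three integrations by parts in $s$ give
\begin{equation}\label{ibp}
\|\cK\partial_ty\|_*+\|\cK\partial_t^3y-\partial_t\dv(\rho\nabla y)\|_*\lesssim\|y\|_{L^\infty}.
\end{equation}

\emph{Assertion 1.} Convolve $e$ in time with a mollifier supported in $[0,\ell^{-k}]$, and call the result $e_0$. Then $e=e_0+\partial_te_1$, with $e_1\in\cM(B\ell^{-k})$.

If $\kappa=1$, put $\psi_1=-\partial_te_1$. If $\kappa=0$, put $\psi_1=\partial_t^3y$, where $y$ has zero mean and solves $\dv(\rho\nabla y)=e_1$. Energy estimates and the Sobolev inequality give $y\in\cM(B\ell^{C-k})$. We fix $k$, depending only on $d$, so that \eqref{ibp} yields
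$$
\|L\psi_1-\partial_te_1\|_*\lesssim B\ell^{-4d-42}.
$$
Note that $\psi_1\in\cM(B\lambda^2)$, since $\omega^3\le\lambda^2$.

Next, $\|\cN e_0\|_m\lesssim B\ell^C\nu^m$. Lemma \ref{l-inverse} gives a solution $(\psi_2,\theta_p)$ of \eqref{control} with right side $e_0$, and \eqref{theta} holds. Convolve $\psi_2$ in time with a mollifier supported in $[0,1/\omega]$. The result $\psi_3$ belongs to $\cM(B\ell^C)$, and \eqref{ibp} gives $\|\cK(\psi_2-\psi_3)\|_*\lesssim Bh\ell^C$. If $\kappa=1$, the identity $\psi_2=\cK\psi_2+\sum M_p\theta_p-e_0$ shows that $\langle\psi_2(t),\vartheta\rangle$ has Lipschitz norm $O(B\ell^C\|\vartheta\|_{C^{10}})$. Hence also $\|\psi_2-\psi_3\|_*\lesssim Bh\ell^C$. We take $\psi=\psi_1+\psi_3$.

\emph{Assertion 2.} Let $H$ be the indicator function of $\{t\ge1/\ell\}$, and let $e=-\sum M_pH$. At equilibrium $e=0$, by homogeneity in $x$ and conservation of mass. The kernel bounds for $k=0$ in the preceding proof show that $\|\cN e\|_m\lesssim\ell^C\nu^m$, and that we may assume $C_\mu(\|\cN e\|_0+\|\cN e\|_1)\le\frac12$. Apply Lemma \ref{l-inverse}, set $\theta^0_p=H+\theta_p$, and mollify $\psi$ in time at scale $1/\omega$ as above.
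\end{proof}

\subsection{Conclusion}\label{s-concl}

\begin{proof}[Proof of Proposition \ref{p-step}]
We fix $b$ large, and then $N_0$ so large that $A\le\lambda^{-C}$ for each of the finitely many exponents $C$ that we need.

If $\|\psi\|_{C^k}\lesssim A\ell\lambda^k$, the terms $F_m$ of the expansion of $f[\vp+\psi]$ satisfy $\|F_m\|_{C^k}\lesssim(A\ell)^m\lambda^{2m+k}$. The remainder after order $m_0$ solves a transport equation with source $\nabla\psi\cdot\nabla_vF_{m_0}$. Hence, for $m_0$ large,
$$
P(\vp+\psi)-P(\vp)=P^\sharp(\psi)+O(\ell^{-N'}),\qquad P^\sharp(\psi)=L\psi+\sum_{m=2}^{m_0}Q_m(\psi,\dots,\psi).
$$
From now on we omit negligible terms. With $(p,q)=\gamma(j)$, set
$$
E=\frac{A^2}{n_*h\Delta},\qquad a_j^0=A\chi_q\Big(\frac{\theta^0_p(t_j)}{\Gamma_j}\Big)^{1/2}.
$$
Since $\frac12\le\theta_p^0\le\frac32$, interpolation gives $|\partial_x^\beta(\theta^0_p)^{\pm1/2}|\lesssim\ell\nu^{|\beta|}$. So $W[a^0]\in\cO(A\ell)$.

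We prove by induction, for $\eps=\Delta^{1/2}\ell^{-n}$ and $n=0,1,\dots$, that there is $\psi$ with
\begin{equation}\label{newton}
\psi-W[a^0]\in\cO(A\Delta^{1/3})+\cM(A^2\lambda^3),\qquad P^\sharp(\psi)-e\in(\cO+\cM)(\eps E).
\end{equation}
We shall use the following fact. The times $t_j$ of a given type form a progression of step $n_*\Delta$. So, for controls satisfying \eqref{theta},
\begin{equation}\label{riemann}
\Big\|\sum_jM_{\gamma(j)}(\cdot,t_j)\big(n_*\Delta\,\chi_q^2\,\theta_p(t_j)\big)-\sum_pM_p\theta_p\Big\|_*\lesssim B\Delta\ell^C .
\end{equation}

\smallskip\noindent\emph{Initial step.}
Take $\psi=W[a^0]+E\psi^0$, with $LW[a^0]\in\cO(A^2)$. We have $h^{-1}\Gamma_j(a_j^0)^2=En_*\Delta\chi_q^2\theta^0_p(t_j)$. Lemmas \ref{l-ql} and \ref{l-mean}, together with \eqref{riemann}, give
$$
\|EL\psi^0+\bar Q(W[a^0],W[a^0])-e\|_*\lesssim E\Delta\ell^C .
$$
By Lemma \ref{l-echo} and \eqref{weak}, this function belongs to $\cM(E\Delta^{1/2})$.

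By Lemma \ref{l-echo}, the other terms of $P^\sharp(\psi)-e$ lie in $\cO(A^2\lambda^C)+\cM(A^3\lambda^C)$. We remove their oscillating part with Lemma \ref{l-pulse}, by adding to $\psi$ an element of $\cO(A^2\lambda^C)$. This changes the nonlinear terms by an element of $(\cO+\cM)(A^3\lambda^C)$. Thus \eqref{newton} holds for $n=0$.

\smallskip\noindent\emph{Induction step.}
Let $\mathsf e\in\cM(\eps E)$ be the mean part of the error in \eqref{newton}. If $\kappa=0$, its spatial average is negligible, and we discard it. Indeed, $P^\sharp(\psi)-e$ has zero average, and harmonics have negligible averages.

Apply assertion 1 of Lemma \ref{l-mean} to $-\mathsf e$. This gives $\psi'\in\cM(\eps E\lambda^2)$ and controls $\theta_p$. Define
$$
a_j'=\frac A{2E}\,\frac{\chi_q\,\theta_p(t_j)}{(\Gamma_j\theta_p^0(t_j))^{1/2}},\qquad\text{so that}\qquad
2h^{-1}\Gamma_ja_j^0a_j'=n_*\Delta\chi_q^2\theta_p(t_j).
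$$
Then $W[a']\in\cO(\eps A\ell^C)$, and we may arrange that $LW[a']\in\cO(\eps A^2)$. Add $\psi'+W[a']$ to $\psi$.

Let $\psi_{\rm o}\in\cO(A\Delta^{1/3})$ be the oscillating part of the former $\psi-W[a^0]$. By Lemma \ref{l-echo}, the new error is
\begin{equation}\label{newerr}
\mathsf e+L\psi'+2\bar Q(W[a^0],W[a'])+\bar Q(2\psi_{\rm o}+W[a'],W[a'])
\end{equation}
plus an element of $\cO(\eps A^2\lambda^C)+\cM(\eps A^3\lambda^C)$. By Lemmas \ref{l-ql} and \ref{l-mean}, and by \eqref{riemann}, the weak norm of \eqref{newerr} is
$$
\lesssim\eps E\big(\ell^{-4d-42}+\Delta^{1/3}\ell^C\big)\lesssim\eps E\ell^{-4d-42}.
$$
By Lemma \ref{l-echo} and \eqref{weak}, the function \eqref{newerr} belongs to $\cM(\eps E/\ell)$. We remove the oscillating error as before, which changes the nonlinear terms by an element of $(\cO+\cM)(\eps A^3\lambda^C)$. This proves \eqref{newton} with $\eps/\ell$ in place of $\eps$.

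\smallskip
The implied constants, the number of harmonics and the widths of the windows grow with $n$, but the exponents $C$ do not. After a number of steps depending only on $N'$, we have $\eps E\le\ell^{-N'}$. The upper bounds on $\psi$ follow from \eqref{newton}, since $\lambda=\ell^{4b}$. Finally, at $t=t_1\le2/\ell$ we have $\psi=2a_1^0\cos(\lambda S_1)+O(A/\ell)$, which gives the lower bound.
\end{proof}

\section{Open sets of unstable data}\label{s-data}

In this section we prove Theorem \ref{t-main} by checking {\bf (H.1)}--{\bf (H.5)}. The next lemma allows us to prescribe the quantities involved.

\begin{lemma}\label{l-indep}
Let $R_1,\dots,R_k$ be real affine functions whose zero sets are distinct hyperplanes, each meeting an open set $U\subset\R^d$. As $\mathsf p$ runs over the monomials of degree at most two, the real numbers $\int g\,\mathsf p\,dv$ and the complex numbers $\int g\,\mathsf p\,(R_l-i0)^{-3}dv$ can be prescribed arbitrarily by a real $g\in C_c^\infty(U)$. The function $g$ can be chosen to depend linearly on the prescribed values, and smoothly on small changes of the $R_l$.
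\end{lemma}

\begin{proof}
Suppose that $\mathsf p_0+\sum_l\Re(\mathsf p_l(R_l-i0)^{-3})=0$ in $U$, where the polynomials have degree at most two, $\mathsf p_0$ is real, and the other $\mathsf p_l$ are complex. Off the hyperplanes, this is an identity between rational functions. It forces $R_l^3$ to divide $\Re\mathsf p_l$. So $\Re\mathsf p_l=0$ and $\mathsf p_0=0$.

Near a generic point of the $l$-th hyperplane, we are left with $\Im\mathsf p_l\,\delta''(R_l)=0$. Thus $R_l^3$ divides $\Im\mathsf p_l$, which also vanishes. The functionals are therefore linearly independent. They define an isomorphism on some finite-dimensional subspace of $C_c^\infty(U)$, and this persists for nearby $R_l$.
\end{proof}

\subsection{Choice of the equilibrium}

Let $\mu$ be as in Theorem \ref{t-main}. Choose neutral modes $\zeta_p$ whose wave vectors form a basis of unit vectors, and put $R_p=\tau_p+\xi_p\cdot v$. We take $v_*$ so large that the ball $\{|v|<v_*\}$ contains $\supp\mu$ and meets each $\Pi_p$.

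\begin{lemma}\label{l-generic}
After an arbitrarily small change of $\mu$ in $\cX$ and of the $\zeta_p$, the following holds. Assumptions {\bf (H.1)} and {\bf (H.2)} are satisfied, each $\xi_p$ is a multiple of an integer vector, and $\mu>0$ on the closure of an open set $U$ which meets every $\Pi_p$.
\end{lemma}

\begin{proof}
For each $p$, add to $\mu$ a small radial bump centered on $\Pi_p$ and supported away from the other hyperplanes. This does not change the numbers $\Im D(\zeta_p)$. The functions $1,R_1^{-2},\dots,R_d^{-2}$ are independent on any open set. So the mass and the numbers $\Re D(\zeta_p)$ can be restored by a small correction, supported off the hyperplanes in a compact set where the original $\mu$ is positive. This provides $U$.

Next, move the $\xi_p$ slightly, so that their directions are rational and no two are orthogonal. For a unit vector $e\perp\xi_p$, we have at $\zeta_p$
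\begin{equation}\label{Dder}
D+\kappa=\int\frac{R_p\,\mu\,dv}{(R_p-i0)^3},\qquad D_\tau=-2\int\frac{\mu\,dv}{(R_p-i0)^3},\qquad e\cdot D_\xi=-2\int\frac{e\cdot v\,\mu\,dv}{(R_p-i0)^3}.
\end{equation}
By Lemma \ref{l-indep}, a small correction of mass zero restores $D=0$ and makes $\Im(\overline{D_\tau}\,e\cdot D_\xi)\ne0$. Thus {\bf (H.1)} holds.

It remains to obtain {\bf (H.2)}. Let $\mathcal Y$ be the Fr\'echet space of real smooth $g$, supported in $\overline U$, with $\int g\,dv=0$ and $\int g(R_p-i0)^{-2}dv=0$ for all $p$. Adding a small $g\in\mathcal Y$ preserves all that we have obtained.

For a unit vector $\xi$, let $I(\xi)=\{p:\xi\cdot\xi_p\ne0,\ \xi\ne\pm\xi_p\}$. This set is not empty. The set where $I(\xi)=I$ is a finite union of manifolds of dimension at most $|I|-1$. A failure of {\bf (H.2)} at $(\tau,\xi)$ implies one of the following systems, in which $p$ runs over $I=I(\xi)$:
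\begin{itemize}
\item $\Im\tau<0$ and $D=\mathfrak m_p=0$: these are $2|I|+2$ real equations, with at most $|I|+1$ parameters;
\item $\tau$ is real, $(\tau,\xi)\notin\{\pm\zeta_1,\dots,\pm\zeta_d\}$, and $\Re D=\Re\mathfrak m_p=0$: these are $|I|+1$ equations, with at most $|I|$ parameters;
\item $(\tau,\xi)\in\{\pm\zeta_1,\dots,\pm\zeta_d\}$ and $\Re\mathfrak m_p=0$: these are $|I|$ equations, with no parameter.
\end{itemize}

The equations are affine in $g$, and we claim that their linear parts are independent on $\mathcal Y$. Put $R=\tau+\xi\cdot v$. A relation would give, for $g\in C_c^\infty(U)$ supported off $\{R=0\}$,
$$
\Re\Big(z_0\int\frac g{R^2}+\sum_{p\in I}z_p\int\frac{\delta(R_p)\,\xi_p\cdot\nabla g}{R^2}\Big)=z\int g+\sum_{p=1}^d\Re\Big(z_p'\int\frac g{(R_p-i0)^2}\Big).
$$
Here $z$ is real, $z_0$ and the $z_p$ are real if $\tau$ is real, and $z_0=0$ in the third case. Off the hyperplanes, comparing poles gives $z_0=z=\Re z_p'=0$. Comparing the coefficients of $\xi_p\cdot\nabla g$ on $\Pi_p$ then shows that $\Re(z_pR^{-2})$ is constant on an open part of $\Pi_p$. Since $R$ is not constant there, $z_p=0$. This proves the claim.

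Take a compact part of one of the parameter manifolds. The set of $g\in\mathcal Y$ for which the system has a solution there is closed. It also has empty interior. Indeed, choose a finite-dimensional $\mathcal Y_0\subset\mathcal Y$ on which the equations stay independent near this compact part. In any translate of $\mathcal Y_0$, the bad $g$ lie in the projection of a manifold of dimension less than $\dim\mathcal Y_0$, which is a null set. Baire's theorem concludes the proof.
\end{proof}

We fix such a $\mu$, and take $\mathcal V$ and $\eps_0$ from Theorem \ref{t-frame}. We now construct data arbitrarily close to $\mu$ which satisfy {\bf (H.3)}--{\bf (H.5)}. They differ from $\mu$ only for $v\in U$, have density one, and have moments of order at most two independent of $x$. Hence they belong to $\cX$, and $\vp_*(0)=0$.

\subsection{Dimensions $d\ge3$}

The neutral modes near $\zeta_p$ with $|\xi|=1$ form a manifold of dimension $d-2\ge1$. Choose distinct modes $\zeta_\gamma^0$ on these manifolds, one near $\zeta_p$ for each type $\gamma=(p,q)$, and put $R^0_\gamma=\tau_\gamma^0+\xi_\gamma^0\cdot v$. Move them slightly, so that any $d$ of the unit vectors $\xi^0_\gamma$ are independent and no $d+1$ of the hyperplanes $\{R^0_\gamma=0\}$ meet. By Lemma \ref{l-indep}, they are neutral modes of a probability density $\mu'$ close to $\mu$. Let $\eta_\gamma$ be the projection of $\xi_\gamma^0$ on $e_p^\perp$.

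Let $\epsilon>0$ be small. By Lemma \ref{l-indep}, there are $g_q\in C_c^\infty(U)$ with the following properties. They annihilate the polynomials of degree at most two. They annihilate $\mathsf p\,(R^0_\gamma-i0)^{-3}$ for all $\gamma$ and all affine $\mathsf p$. Finally,
$$
\int\frac{v_1\,g_q\,dv}{(R^0_\gamma-i0)^2}=\begin{cases}(1+i\epsilon)\,D_\tau[\mu'](\zeta^0_\gamma)&\text{if }\gamma=(p,q)\text{ for some }p,\\0&\text{otherwise.}\end{cases}
$$
For small $\delta>0$, set
$$
f_0=\mu'+\delta\sum_q\sin\big((x-x_q)_1\big)\,g_q(v).
$$

At $t=0$, the fields given by \eqref{eik} are the constants $\zeta^0_\gamma$, so {\bf (H.5)} holds. At $\zeta_\gamma^0$, the derivatives $D_\tau$ and $D_\xi$ do not depend on $x$, and $D_x=0$. Since $\partial_tf=-v\cdot\nabla_xf_0$, we have
$$
D_t=-\delta(1+i\epsilon)\,\mathsf c\,D_\tau,\qquad\mathsf c=\cos\big((x-x_q)_1\big)\ge\cos1\quad\text{on }\overline\Omega_q .
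$$
Thus $\mathcal B_\gamma=-\delta\epsilon\,\mathsf c\,|D_\tau|^2<0$, which is {\bf (H.3)}.

Differentiating $D(t,x,\zeta_\gamma)=0$ in time gives
$$
\partial_t\tau_\gamma+\frac{D_\xi}{D_\tau}\cdot\nabla\partial_t\sigma_\gamma=\delta(1+i\epsilon)\,\mathsf c .
$$
The imaginary part is a transport equation for $\partial_t\sigma_\gamma$. Its vector field is constant and transversal to the initial hyperplane of \eqref{eik}, on which $\partial_t\sigma_\gamma=0$. Hence $\nabla\partial_t\sigma_\gamma=O(\delta\epsilon)$. The real part then gives
$$
\cT R_\gamma=\partial_t\tau_\gamma+v\cdot\nabla\partial_t\sigma_\gamma=\delta(\mathsf c+O(\epsilon))>0\qquad\text{for }x\in\overline\Omega_q,\ |v|\le v_*,
$$
which is {\bf (H.4)}.

\subsection{Dimension two}

Here {\bf (H.5)} is automatic, and we take $\eta_\gamma=\xi_p$. However, a single neutral ray must now satisfy {\bf (H.3)} and {\bf (H.4)} on the whole torus. We obtain this from a quadratic effect.

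Fix $p$. Let $(\tau,\xi)(t,x)$ be the neutral mode near $\zeta_p$ with $|\xi|=1$, and let $R=\tau+\xi\cdot v$. Let $a$ be the angle from $\xi_p$ to $\xi$, and let $n$ be the rotation of $\xi$ by $\pi/2$. Write $\partial_\parallel=\xi\cdot\nabla_x$, $\partial_\perp=n\cdot\nabla_x$, $D_n=n\cdot D_\xi$, and
$$
J=\int\frac{vf\,dv}{(R-i0)^2}=J_\parallel\,\xi+J_\perp n .
$$
A superscript $0$ denotes the value for $\mu$.

Let $k_p\in\mathbb Z^2$ be a positive multiple of $\xi_p$, and put $y=k_p\cdot x$. Let $\epsilon$ have modulus $1/(2v_*)$ and the sign of $\Im(\overline{D^0_\tau}D^0_n)$. Put $Z=(D_\tau^0+\epsilon D_n^0)/|k_p|$. By Lemma \ref{l-indep}, for small $\delta>0$ there is $f_0=\mu+O(\delta)$ in $C^\infty$ such that, at $t=0$ and for both values of $p$,
\begin{equation}\label{presc}
\tau=\tau_p,\qquad a=\delta^2\sin y,\qquad J_\perp=J_\perp^0+\delta Z\cos y,\qquad J_\parallel=J_\parallel^0-J^0_\perp a .
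\end{equation}
Indeed, this amounts to prescribing the integrals of $f_0$ against $\mathsf p\,(R-i0)^{-3}$ for $\mathsf p=R,\ Rv_1,\ Rv_2$.

Since $v=(R-\tau)\xi+(n\cdot v)n$, we have at $t=0$
$$
\cT R=u_0+u_1\,n\cdot v+(n\cdot v)^2\partial_\perp a+R\,(n\cdot v)\,\partial_\parallel a,\qquad
u_0=\partial_t\tau,\quad u_1=\partial_ta-\tau\partial_\parallel a .
$$
The integral $\int f(R-i0)^{-2}dv$ equals $\kappa$ at all times. The Vlasov equation therefore gives
$$
\dv J=-2\int\frac{f\,\cT R}{(R-i0)^3}\,dv=u_0D_\tau+u_1D_n-2J_\perp\partial_\parallel a+O(|\partial_\perp a|),
$$
where we used \eqref{Dder}.

Now $\dv\xi=\partial_\perp a$ and $\dv n=-\partial_\parallel a$. On functions of $y$, we have $\partial_\parallel=|k_p|\cos a\,\partial_y$ and $\partial_\perp=-|k_p|\sin a\,\partial_y$. In particular, $\partial_\perp a=O(\delta^4)$. From \eqref{presc} we get
$$
u_0D_\tau+u_1D_n=\partial_\parallel J_\parallel+J_\perp\partial_\parallel a+\partial_\perp J_\perp+O(\delta^4)
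=|k_p|\,\delta^3Z(\cos^2y+\sin^2y)+O(\delta^4).
$$
The numbers $D^0_\tau$ and $D^0_n$ are independent over $\R$, so
$$
(u_0,u_1)=\delta^3(1,\epsilon)+O(\delta^4).
$$
On $\{R=0,\ |v|\le v_*\}$ we obtain $\cT R\ge\delta^3/2+O(\delta^4)>0$, which is {\bf (H.4)}.

Finally, $\zeta_\gamma=\alpha(\tau,\xi)$ with $\alpha>0$. Since $\alpha\xi$ is a gradient, $\partial_\perp\alpha=\alpha\,\partial_\parallel a$. The vector $\Im(\overline{D_\tau}D_\xi)$ is parallel to $n$. By \eqref{bracket}, $\mathcal B_\gamma$ has the sign of
$$
\Im(\overline{D_\tau}D_n)\,(\tau\partial_\perp\alpha-\alpha\partial_ta)=-\alpha\,u_1\Im(\overline{D_\tau}D_n)<0,
$$
which is {\bf (H.3)}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t-main}]
In any neighborhood of the original equilibrium, we have found a datum in the interior of $\mathcal V$ which satisfies {\bf (H.3)}--{\bf (H.5)}. For fixed $\eta_\gamma$, these conditions are open in $\cX$, by compactness. They hold on an open neighborhood $\mathcal U$ of this datum, and Theorem \ref{t-frame} gives assertions 2 and 3.

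For assertion 1, let $f_0\in\mathcal U$ and $x\in\T^d$. The profile $f_0(x,\cdot)$ has a neutral mode at which $\Im(D_\xi/D_\tau)\ne0$. Extend $D$ smoothly across $\Im\tau=0$. At the neutral mode, its differential in $\tau$ is complex linear and invertible. The implicit function theorem gives a branch of zeros $\tau(\xi)$, with $\nabla\tau=-D_\xi/D_\tau$ at that point. Hence $\Im\tau(\xi)<0$ for an open set of wave vectors $\xi$, and the profile is Penrose unstable.
\end{proof}

\end{document}
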